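\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\setlist[enumerate,1]{leftmargin=*,label=\upshape{(\arabic*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\modu}{mod}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\Dsg}{\mathbf{D}_{\mathrm{sg}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
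\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bE}{\mathbf{E}}

\begin{document}
\title{The singularity category of a minimal surface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $R$ be a rational surface singularity with reduced fundamental cycle. We prove that a normal surface singularity is singularly equivalent to $R$ if and only if it has the same resolution graph as $R$. For one implication, we construct a singular equivalence between $R$ and a tiled order defined by the graph. For the other, we recover the graph from the action of the syzygy functor on certain elementary modules.
\end{abstract}
\maketitle

\section{Introduction}
Let $R$ be a noetherian $\C$-algebra. Its \emph{singularity category} $\Dsg(R)$ is the Verdier quotient of $\mathbf{D}^{\mathrm b}(\modu R)$ by the perfect complexes \cite{Buc,Orl}. Two algebras are \emph{singularly equivalent} if their singularity categories are triangle equivalent.

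It is a basic problem to decide which complete local commutative algebras are singularly equivalent. For isolated hypersurface singularities and dg enhanced equivalences, it is solved in \cite{HK,Kal2}: the only source is Kn\"orrer periodicity \cite{Kno}. Much less is known for non-Gorenstein rings, whose singularity categories are not Hom-finite. In the list of known equivalences in \cite[Section~1]{Kal2}, the only non-Gorenstein surfaces are the quotient singularities $\frac1n(1,1)$; see also \cite{Kal1}. Stable categories of special modules over rational surface singularities are described in \cite{KIWY}, and every cyclic quotient surface singularity is singularly equivalent to a finite dimensional algebra by \cite{KK}. These results do not decide when two surface singularities are singularly equivalent.

By a \emph{surface singularity} we mean a nonregular complete normal local $\C$-algebra of dimension two with residue field $\C$. Its \emph{resolution graph} is the weighted dual graph of its minimal good resolution. It is \emph{minimal} if it is rational and its fundamental cycle is reduced \cite{Kol,Spi}. Equivalently, the graph is a tree of rational curves $E_i$, and $-E_i^2$ is at least the valence of $E_i$ for each $i$. Trees of every shape occur. We solve the problem for surfaces when one of the two singularities is minimal.

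\begin{thm}\label{main}
Let $R$ be a minimal surface singularity, and let $R'$ be any surface singularity. Then $\Dsg(R)$ and $\Dsg(R')$ are triangle equivalent if and only if $R$ and $R'$ have isomorphic resolution graphs.
\end{thm}

By \cite{Neu}, this says that the singular equivalence class of $R$ among surface singularities is its oriented topological type. In particular, $\Dsg(R)$ determines $R$ exactly when $R$ is taut in the sense of \cite{Lau}. We do not treat pairs in which neither singularity is minimal.

The theorem is the combination of three statements. To a finite tree $\T$ we attach a tiled order $H(\T)$ over $\C[[f]]$, defined by the distances between the leaves. For a minimal singularity $R$, denote by $\T(R)$ the tree obtained from the resolution graph by attaching new leaves until each $E_i$ has valence $-E_i^2$. The weighted graph and the unweighted tree $\T(R)$ determine each other.

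\begin{prop}\label{propA}
A minimal surface singularity $R$ is singularly equivalent to $H(\T(R))$.
\end{prop}

\begin{prop}\label{propB}
If $H(\T)$ and $H(\T')$ are singularly equivalent, then the trees $\T$ and $\T'$ are isomorphic.
\end{prop}

\begin{prop}\label{propC}
A surface singularity which is singularly equivalent to some $H(\T)$ is minimal.
\end{prop}

Our elementary modules are modelled on those in Shen's work on Nakayama algebras \cite{Shen}, which builds on \cite{Rin}. Shen confines all high syzygies to a small subcategory made of elementary modules, and computes the singularity category there. He then reads off invariants of the resolution quiver from the result. An analogue of the first step appears twice here: for $R$ itself, and for a stable endomorphism algebra of its syzygies. The new difficulty is that the syzygy functor is not invertible on these subcategories, so a singular equivalence need not match the elementary modules. It only intertwines certain linear maps. We show that these maps determine a Kirchhoff polynomial of the tree, and that this polynomial determines the tree. For related uses of stabilization, we refer to \cite{Chen,CW,Kal1}.

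Section 2 collects known facts. Proposition~\ref{propA} is proved in Section 3, and Proposition~\ref{propB} in Sections 4 and 5. Section 6 contains the proofs of Proposition~\ref{propC} and Theorem~\ref{main}.

All categories and functors are $\C$-linear. All trees are finite and have at least three vertices.

\section{Preliminaries}
For a noetherian algebra $A$, we write $\modu A$ for the category of finitely generated right modules, $\sHom_A$ for stable homomorphisms, and $\Omega$ for the syzygy functor.

\begin{lem}[{\cite{KV}, \cite[Corollary~3.9]{Bel}}]\label{KV}
Every object of $\Dsg(A)$ is isomorphic to a shift of a module. For modules $M$ and $N$, there are natural isomorphisms $M\simeq(\Omega M)[1]$ and
\[\Hom_{\Dsg(A)}(M,N)\simeq\varinjlim_n\sHom_A(\Omega^nM,\Omega^nN).\]
\end{lem}

A three-term complex in an additive category is called \emph{exact} if it becomes exact under every functor $\Hom(M,-)$. Let $\cA$ be a Hom-finite Krull--Schmidt category with finitely many indecomposable objects. An \emph{$\cA$-module} is a contravariant functor to finite dimensional vector spaces. A functor $U\colon\cA\to\cA'$ between two such categories extends to a right exact functor on modules, which sends $\cA(-,M)$ to $\cA'(-,UM)$. The extension is exact if $U$ preserves exact complexes.

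Let $(R,\m)$ be a rational surface singularity. Denote by $\pi\colon X\to\operatorname{Spec}R$ its minimal resolution, by $E=\sum E_i$ the exceptional curve, and by $Z$ the fundamental cycle. Recall that $E$ is a normal crossing tree of projective lines, that $H^1(\cO_X)=0$, and that $H^2$ vanishes on coherent sheaves. The canonical bundle $\omega_X$ has nonnegative degree on each $E_i$.

\begin{lem}\label{rat}
The following statements hold.
\begin{enumerate}
\item We have $\m\cO_X=\cO_X(-Z)$ and $H^0(\cO_Z)=\C$.
\item A line bundle on $X$ is determined by its degrees on the $E_i$. It is globally generated if these are nonnegative.
\item For a reflexive $R$-module $N$, the sheaf $\widetilde N=\pi^*N/\mathrm{torsion}$ is locally free, and $H^0(\widetilde N)=N$.
\item Assume that $Z=E$. Let $\cL_i$ be the line bundle of degree $-\delta_{ij}$ on $E_j$. Then the syzygy of any reflexive module is a direct sum of copies of $R$ and of the modules $H^0(\cL_i)$.
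\end{enumerate}
\end{lem}

\begin{proof}
See \cite{Art} for (1), \cite[Theorem~12.1]{Lip} for (2), and \cite{AV,Esn} for (3). By \cite[Theorem~2.7]{IW}, the syzygies of reflexive modules are the duals of the special modules. These are classified in \cite[Theorem~1.2]{Wun}, which gives (4).
\end{proof}

A \emph{curvette} is a smooth irreducible nonexceptional curve $C\subset X$ which meets $E$ transversally at a smooth point of $E$. There is one through each such point. Choose disjoint curvettes $C_p$, exactly $-Z\cdot E_i$ of which meet $E_i$. By Lemma~\ref{rat}(2), there is an element $f\in\m$ with
\begin{equation}\label{div}
\operatorname{div}f=Z+\sum\nolimits_pC_p.
\end{equation}

Let $\T$ be a tree. Denote by $\partial\T$ its set of leaves, and put $e=|\partial\T|$. The other vertices are \emph{inner}. We write $p^+$ for the neighbour of a leaf $p$, $[a,b]$ for the path from $a$ to $b$, and $d$ for the distance. The \emph{depth} $h(a)$ of a vertex is its distance from $\partial\T$; compare \cite{Spi}.

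\section{A tiled order}
In this section, we show that the syzygies over a minimal singularity are modelled by a category which depends only on its tree.

Let $\T$ be a tree and $O=\C[[f]]$. Let $\cC$ be the additive $O$-linear category with one indecomposable object $L_a$ for each vertex $a$, such that $\cC(L_a,L_b)$ is free on one generator $g_{ab}$ and
\[g_{bc}\,g_{ab}=f^{d(b,[a,c])}g_{ac}.\]
This is associative, since $2d(b,[a,c])=d(a,b)+d(b,c)-d(a,c)$. Set
\[H=H(\T)=\End_\cC\Big(\bigoplus\nolimits_{p\in\partial\T}L_p\Big).\]
It is a tiled order in the algebra of $e\times e$ matrices over $\C((f))$. Denote by $\cP=\cP(\T)$ the quotient of $\cC$ by the ideal generated by the $L_p$ with $p\in\partial\T$. Then $\cP(L_i,L_j)\simeq O/(f^l)$, where $l$ is the least depth of a vertex on $[i,j]$.

For a vertex $a$ of valence $b$, consider the complex
\[\eta_a\colon\quad L_a^{b-1}\longrightarrow\bigoplus\nolimits_{c\sim a}L_c\longrightarrow L_a.\]
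Here, $c$ runs over the neighbours of $a$, the first term is the kernel of the sum map $L_a^b\to L_a$, and the two maps have components $g_{ac}$ and $g_{ca}$. The link between trees and orders of global dimension two in the next lemma is classical; compare \cite{WR}.

\begin{lem}\label{order}
The following statements hold.
\begin{enumerate}
\item The complex $\cC(-,\eta_a)$ is a projective resolution of the simple functor $S_a$.
\item The functor $\cC(\bigoplus_pL_p,-)$ identifies $\cC$ with a full subcategory of $\modu H$ which contains the projective modules and is closed under kernels.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Evaluate at $L_x$. If $x\ne a$, let $c_0$ be the neighbour of $a$ on $[x,a]$. Composition with $g_{c_0a}$ is bijective, and so is composition with $g_{ac}$ for $c\neq c_0$. Hence the second map is onto, and both its kernel and the first term project isomorphically onto the components with $c\ne c_0$. If $x=a$, then composition with each $g_{ac}$ is bijective, and $g_{ca}g_{ac}=f$. So the only homology is $O/(f)$, at the right end.

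(2) By (1), the $O$-order $\End_\cC(\bigoplus_aL_a)$ has global dimension at most two. Thus $\cC$ has kernels, and the functor preserves them. An $H$-linear map from $L_a$ to $L_b$ has the form $\lambda g_{ab}$ with $\lambda\in\C((f))$. Choose a leaf $p$ with $a\in[p,b]$. Then $g_{pa}$ is sent to $\lambda g_{pb}$, whence $\lambda\in O$.
\end{proof}

Consequently, $\cP$ is a full subcategory of the stable module category of $H$. It is closed under $\Omega$ and contains all second syzygies.

Now let $R$ be minimal, and choose $f$ as in \eqref{div}. Writing $E_p=C_p$, we identify $\T=\T(R)$ with the dual graph of $\operatorname{div}f$. For adjacent vertices $a$ and $c$, let $B_{ac}$ be the sum of the curves $E_x$ with $c\in[a,x]$. Then $B_{ac}+B_{ca}=\operatorname{div}f$, and so $B_{ac}\cdot E_j=\delta_{aj}-\delta_{cj}$ for inner $j$.

Fix a leaf $o$. Define divisors by $D_o=0$ and $D_c=D_a+B_{ac}$, where $a$ is the neighbour of $c$ on $[o,c]$. The line bundle $\cL_a=\cO_X(D_a)$ has degree $-\delta_{aj}$ on $E_j$; in particular, it is trivial for a leaf. Sending $g_{ab}$ to multiplication by $f^{d(a,[o,b])}$ defines a functor $L_a\mapsto\cL_a$. For adjacent vertices, the map $\cL_a\to\cL_c$ has zero divisor $B_{ac}$. Taking global sections, we obtain a functor
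\[\Phi\colon\cC\longrightarrow\modu R,\qquad L_a\longmapsto N_a=H^0(\cL_a).\]

\begin{lem}\label{geom}
Let $i$ be an inner vertex and $x$ any vertex. Then $N_i$ is not free, and
\[0\to\Hom_R(N_x,N_i)^{b-1}\to\bigoplus\nolimits_{c\sim i}\Hom_R(N_x,N_c)\to\Hom_R(N_x,N_i)\]
is exact. The last map is onto for $x\neq i$, and its cokernel is spanned by the identity for $x=i$.
\end{lem}

\begin{proof}
We claim that $\eta_i$ gives an exact sequence
\begin{equation}\label{sheaves}
0\to\cL_i^{b-1}\to\bigoplus\nolimits_{c\sim i}\cL_c\to\cL_i\to\cO_{E_i}(-1)\to0.
\end{equation}
Locally $f=\varepsilon\prod_c\beta_c$, where $\varepsilon$ and $\beta_c$ are equations of $E_i$ and $B_{ic}$. The two maps have components $\beta_c$ and $f/\beta_c$. The divisors $B_{ic}$ are disjoint, so there is a $c_0$ such that $\beta_c$ is a unit for $c\neq c_0$. Hence the second map has image $\varepsilon\cL_i$, and both its kernel and the first term project isomorphically onto the components with $c\neq c_0$. This proves the claim.

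By \eqref{sheaves}, the map $\bigoplus_cH^1(\cL_c)\to H^1(\cL_i)$ is onto. So the finite dimensional functor $L_a\mapsto H^1(\cL_a)$ on $\cP$ equals its radical, and thus vanishes. The bundles $\cL_x^{-1}$ and $\omega_X$ are globally generated. It follows that
\[H^1(\cL_x^{-1}\otimes\cL_a)=0=H^1(\omega_X\otimes\cL_x\otimes\cL_a^{-1})\]
for all $x$ and $a$. By duality, the second equality gives $H^1_E(\cL_x^{-1}\otimes\cL_a)=0$. Hence sections of $\cL_x^{-1}\otimes\cL_a$ extend across $E$, and $\Hom_X(\cL_x,\cL_a)=\Hom_R(N_x,N_a)$. In particular, $N_i\not\simeq R$. Now apply $\Hom_X(\cL_x,-)$ to \eqref{sheaves}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propA}]
We first show that $\Phi$ preserves short exact sequences of $H$-modules with terms in $\cC$. Such a sequence gives a projective resolution of a functor on $\cC$ which vanishes at the leaves. This functor has a finite filtration by the $S_i$ with $i$ inner. So the sequence lies in the triangulated subcategory of $\mathbf{K}^{\mathrm b}(\cC)$ generated by these $\eta_i$. Each $\Phi(\eta_i)$ is acyclic by Lemma~\ref{geom}, applied to a leaf $x$.

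Next we show that the maps $\cP(L_x,L_i)\to\sHom_R(N_x,N_i)$ are bijective for inner $x$ and $i$. The targets form a finite dimensional covariant functor on $\cP$. By Lemma~\ref{geom} and Nakayama's lemma, it is generated by the identity of $N_x$. This gives surjectivity.

Denote the kernels by $K(L_i)$. An element $\varphi\in K(L_i)$ is not invertible, so $\varphi=\sum_cg_{ci}\varphi_c$. Since $\sHom_R(N_x,-)$ is half exact, $(\Phi\varphi_c)_c$ comes from $\sHom_R(N_x,N_i)^{b-1}$. Using surjectivity, we may subtract a lift and assume that $\varphi_c\in K(L_c)$ for all $c$. Thus $K$ equals its radical, and $K=0$.

The free $R$-module $W=\Phi(\bigoplus_pL_p)$ is a left $H$-module. By the first paragraph, $M\otimes_H^{\mathbf L}W\simeq\Phi M$ for $M\in\cC$. As $\cC$ contains all second syzygies, $-\otimes^{\mathbf L}_HW$ preserves bounded complexes. It induces a triangle functor $\Dsg(H)\to\Dsg(R)$. This functor is fully faithful by Lemma~\ref{KV} and the bijections above. It is dense by Lemma~\ref{rat}(4).
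\end{proof}

\section{Elementary modules}
In this section, we find linear maps attached to a tree which are intertwined by every singular equivalence.

An inner vertex is \emph{shallow} if its depth is one, and \emph{deep} otherwise. Let $V$ be the set of shallow vertices, and let $m_v$ be the number of leaves adjacent to $v\in V$. Denote by $\cA\subseteq\cP$ the additive subcategory generated by the $L_v$ with $v\in V$, and put $P_v=\cA(-,L_v)$. Restriction $j^*$ from $\cP$-modules to $\cA$-modules has a left adjoint $j_!$, with $j_!P_v=\cP(-,L_v)$. A $\cP$-module $F$ is \emph{deep} if $j^*F=0$.

A \emph{cell} is either a connected component of the set of deep vertices, or an edge joining two shallow vertices. We call it \emph{real} in the first case and \emph{virtual} in the second. Denote by $\partial Y$ the set of shallow vertices adjacent to a cell $Y$; it has at least two elements. For $v\in\partial Y$, let $V(Y,v)$ be the set of shallow vertices whose path to $Y$ passes through $v$, including $v$ itself.

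For a real cell $Y$, the set $\T_Y=Y\cup\partial Y$ is a tree with leaves $\partial Y$. We write $v^+$ for the neighbour in $Y$ of $v\in\partial Y$. We have
\[\overline\cP:=\cP/[\cA]=\prod\nolimits_{Y\text{ real}}\cP(\T_Y),\]
and the deep modules are the $\overline\cP$-modules.

Suppose that a functor $U\colon\cP\to\cP'$ sends $\cA$ into $\cA'$. It induces a functor $\overline U$ between the quotients. The extension of $\overline U$ to modules sends $F$ to the largest deep quotient of $UF$, as one checks on projective modules.

To distinguish it from syzygies of $\cP$-modules, we denote by $T$ the extension of $\Omega\colon\cP\to\cP$ to modules.

\begin{lem}\label{syz}
The following statements hold.
\begin{enumerate}
\item The functor $\Omega$ preserves $\cA$, and it induces on each $\cP(\T_Y)$ the syzygy functor of $H(\T_Y)$.
\item For each $\cP$-module $F$, there is a natural exact sequence
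\[0\to j^*TF\to\bigoplus\nolimits_{p\in\partial\T}P_{p^+}\otimes F(L_{p^+})\to j^*F\to0.\]
\item The functor $T$ is exact and faithful, and it preserves deep modules.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For inner $i$, the module $\Omega L_i$ is the kernel of $(g_{pi})\colon\bigoplus_pL_p\to L_i$. Let $q$ be a leaf. If $(\lambda_pg_{qp})_p$ lies in this kernel, then $\sum_p\lambda_pf^{d(p,[q,i])}=0$, and so $f$ divides $\lambda_q$. Hence the kernel lies in the image of the monomorphism $\bigoplus g_{p^+p}$. Since $g_{pi}g_{p^+p}=fg_{p^+i}$, we obtain
\begin{equation}\label{ker}
\Omega L_i\simeq\Ker\Big((g_{p^+i})\colon\bigoplus\nolimits_pL_{p^+}\to L_i\Big).
\end{equation}
In both descriptions, $\Omega g_{ij}$ is induced by the diagonal matrix with entries $f^{d(i,[p^+,j])}$, which lifts $g_{ij}$.

The map in \eqref{ker} is a right approximation by objects of depth at most one. Modulo these objects, the kernel of such an approximation is a well-defined functor. For shallow $i$, the map splits, so $\Omega L_i\in\cA$. For $i$ in a real cell $Y$, another approximation is $\bigoplus_{v\in\partial Y}L_v\to L_i$. Its kernel may be computed in the tree $\T_Y$. Indeed, on objects from $\T_Y$ we have $\cC(L_x,-)\simeq\cC(L_y,-)$, where $y$ is the vertex of $\T_Y$ nearest to $x$.

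(2) For $v\in V$, applying $\cC(L_v,-)$ to \eqref{ker} gives a short exact sequence of free $O$-modules. It remains exact modulo $f$. Taking $v=q^+$, we see that $\Omega L_i$ has no summand $L_q$ with $q$ a leaf, because $f$ divides every $g_{qp^+}g_{q^+q}$. So reduction modulo $f$ gives the required sequence for $F=\cP(-,L_i)$. It is natural by the formula for $\Omega g_{ij}$. It extends to all $F$, since its three terms are right exact in $F$ and the last one is exact.

(3) Represent a morphism $M\to N$ in $\cP$ by an epimorphism of $H$-modules, with kernel $K\in\cC$. Then $K\to M\to N$ is exact in $\cP$. By the horseshoe lemma, so is $\Omega K\to\Omega M\to\Omega N$. Hence the first derived functor of $T$ vanishes, and $T$ is exact. By (2), $T$ preserves deep modules, and $\dim j^*TS_v=m_v|V|-1>0$ for $v\in V$. By (1) and induction on $\T$, it kills no deep simple module either.
\end{proof}

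It follows that the canonical functor $\iota\colon\cP\to\Dsg(H)$ is faithful. Denote by $T_0$ the extension of $\Omega|_\cA$ to $\cA$-modules. Then $T_0\simeq j^*Tj_!$, and $T_0$ is exact by (2).

The module $P_v$ has basis $\{g_{uv}\}_{u\in V}$. For a cell $Y$ and $v\in\partial Y$, define the \emph{elementary module} $\Delta_{Y,v}$ to be the quotient of $P_v$ with support $V(Y,v)$. There is an exact sequence
\begin{equation}\label{elem}
0\to\bigoplus\nolimits_{w\in\partial Y\setminus\{v\}}\Delta_{Y,w}\to P_v\to\Delta_{Y,v}\to0.
\end{equation}
Let $\cD$ be the category of finite direct sums of projective and elementary modules, and $\underline\cD$ its quotient by the projective modules.

\begin{lem}\label{D}
The category $\cD$ consists of the direct summands of kernels of maps between projective $\cA$-modules. The category $\underline\cD$ is semisimple, and the $\Delta_{Y,v}$ are its pairwise non-isomorphic simple objects.
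\end{lem}

\begin{proof}
The category $\cA$ is given by a monomial algebra. Its arrows are the $g_{vw}$ with $v\neq w$ in a common $\partial Y$, and its relations are the paths of length two within one cell. For any $v\neq w$, the image of $g_{vw}\colon P_v\to P_w$ is $\Delta_{Y,v}$, where $Y$ is the first cell on $[v,w]$. Second syzygies over a monomial algebra are direct sums of ideals generated by paths \cite[Theorem~I]{ZH}. So they lie in $\cD$. The converse follows from \eqref{elem}.

Consider a nonzero map $\Delta_{Y,v}\to\Delta_{Y',w}$. Up to a scalar, it is induced by $g_{vw}$. If $v=w$, comparing supports gives $Y=Y'$, and the map is a scalar. If $v\ne w$, the image of $P_v\to P_w$ embeds in $\Delta_{Y',w}$, so the map factors through $P_w$. Finally, elementary modules are not projective by \eqref{elem}.
\end{proof}

The following notion is modelled on shift equivalence of matrices \cite{Wil}. A \emph{comparison} between trees $\T$ and $\T'$ is a pair of functors $U\colon\cP\to\cP'$ and $U'\colon\cP'\to\cP$ with the following properties.
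\begin{enumerate}[label=\upshape(C\arabic*)]
\item Both commute with $\Omega$, and $U'U\simeq\Omega^n$ and $UU'\simeq\Omega^n$ for some $n$.
\item Their extensions to modules, again denoted by $U$ and $U'$, are exact.
\item For each $l$, both preserve direct sums of objects $L_i$ with $h(i)\leq l$.
\end{enumerate}

\begin{lem}\label{comp}
A triangle equivalence $\Theta\colon\Dsg(H(\T))\to\Dsg(H(\T'))$ gives a comparison between $\T$ and $\T'$.
\end{lem}

\begin{proof}
The category $\cP$ is given by a finite dimensional algebra, and $\iota$ is faithful. By Lemma~\ref{KV}, for large $k$ there is therefore a functor $U$ with $\iota U\simeq\Theta\iota[-k]$. We define $U'$ from $\Theta^{-1}$ in the same way. For the same reason, two functors from $\cP$ or $\cP'$ which become isomorphic after $\iota$ become isomorphic after a power of $\Omega$. So (C1) holds once we compose $U$ and $U'$ with a large power of $\Omega$.

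Consider a three-term complex in $\cP$ with homology module $F$. Its image under $\iota$, evaluated at $\iota(M)[k]$, has homology $\varinjlim_n(T^nF)(\Omega^{n-k}M)$. The transition maps are injective, since $T$ is faithful. Thus the complex is exact if and only if its image is exact. This gives (C2).

Let $\mathfrak n$ be the set of nilpotent endomorphisms of the identity functor of $\Dsg(H)$. We claim that, for $M\in\cP$,
\begin{equation}\label{centre}
\mathfrak n^l\text{ annihilates }\iota M\iff h(i)\le l\text{ for every summand }L_i\text{ of }M.
\end{equation}
The left condition is preserved by equivalences and shifts, so this gives (C3). Since $\End_\cP(L_i)=O/(f^{h(i)})$, the right condition says that $f^l$ annihilates $M$. Multiplication by $f$ lies in $\mathfrak n$, which proves one implication.

Conversely, suppose that $f^l$ annihilates $M$, and hence each $\Omega^nM$. For large $n$, any $l$ given elements of $\mathfrak n$ act on $\iota M$ by central nilpotent elements of the subalgebra $\End_\cP(\Omega^nM)$. Such elements act on each indecomposable summand by a multiple of $f$. So their product is zero.
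\end{proof}

We now pass to linear algebra. For a finite set $S$, denote by $\R_0^S\subseteq\R^S$ the vectors with sum zero. For a subset $S_1\subseteq S$, write $x(S_1)=\sum_{s\in S_1}x_s$. We use three spaces:
\begin{itemize}
\item $\bP=\R^V$, with basis the $P_v$, and its subspace $\bP_0=\R_0^V$;
\item $\bG=\R^V$, the space of dimension vectors of $\cA$-modules, and its quotient $\overline\bG$ by the constant vectors;
\item $\bE=\bigoplus_Y\R^{\partial Y}$, with basis the $\Delta_{Y,v}$, and its subspace $\bE_0=\bigoplus_Y\R_0^{\partial Y}$.
\end{itemize}
Let $Q\colon\bG\to\bP$ be the diagonal matrix with entries $m_v$. Define $\alpha\colon\bE_0\to\bP_0$ by $\Delta_{Y,v}\mapsto P_v$, and let $\beta\colon\bE\to\overline\bG$ send a module to its dimension vector. The cells and the shallow vertices form a bipartite tree. It follows that $\alpha$ is bijective, with
\begin{equation}\label{flow}
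\alpha^{-1}(x)=\big(x(V(Y,v))\big)_{Y,v}.
\end{equation}
For a real cell $Y$, let $\bP_Y$ and $\bG_Y$ be the spaces attached to $\T_Y$. Define $\sigma_Y\colon\R^{\partial Y}\to\bP_Y$ by $\Delta_{Y,v}\mapsto P_{v^+}$, and let $\sigma_Y^*\colon\bG_Y\to\R^{\partial Y}$ be its transpose.

\begin{prop}\label{inter}
Let $(U,U')$ be a comparison between $\T$ and $\T'$. Then $e=e'$, and the following statements hold.
\begin{enumerate}
\item The functor $U$ induces isomorphisms $u_P\colon\bP\to\bP'$, $u_G\colon\bG\to\bG'$ and $u_E\colon\bE\to\bE'$. There is a bijection $Y\mapsto Y'$ of cells such that $u_E$ maps $\R^{\partial Y}$ onto $\R^{\partial Y'}$ and $\bE_0$ onto $\bE_0'$.
\item We have $u_P\alpha=\alpha'u_E$, $u_G\beta=\beta'u_E$ and $u_PQ=Q'u_G$.
\item A cell $Y$ is real if and only if $Y'$ is. In this case there is an induced comparison between $\T_Y$ and $\T_{Y'}$. Its maps $u_{P,Y}$ and $u_{G,Y}$ satisfy $u_{P,Y}\sigma_Y=\sigma_{Y'}u_E$ on $\R_0^{\partial Y}$, and $u_E\sigma_Y^*=\sigma_{Y'}^*u_{G,Y}$.
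\end{enumerate}
\end{prop}

\begin{proof}
Both $U$ and $U'$ are faithful on modules, because $T$ is. We claim that they preserve deep modules. Suppose that $F$ is deep and that $UF$ has a composition factor $S_v$ with $v$ shallow. Then $U'S_v$ is a subquotient of $T^nF$, so it is deep. It is also a quotient of $\cP(-,U'L_v)$, where $U'L_v\in\cA$. Hence $U'S_v=0$, a contradiction.

Let $U_0$ be the extension of $U|_\cA$ to modules. Then $Uj_!\simeq j_!U_0$. The functor $j_!$ is exact up to deep modules, and the counit $j_!j^*\to1$ has deep kernel and cokernel. It follows that $U_0\simeq j^*Uj_!$ is exact, and that $U_0j^*\simeq j^*U$. By Lemma~\ref{D}, $U_0$ sends $\cD$ into $\cD'$. This defines $u_P$, $u_G$ and $u_E$.

(1) By Lemma~\ref{syz}(2), $T_0$ acts on $\bP$ by $x\mapsto x(V)m-x$, where $m=(m_v)$, and on $\bG$ by the transpose. Its eigenvalues are $e-1$ and possibly $-1$. So $u_P$ and $u_G$ are invertible by (C1), and $e=e'$.

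On $\bE$, both $T_0$ and the syzygy functor of $\cA$ act by $J-1$, where $J$ has one all-one block for each cell; see \eqref{elem}. This matrix is invertible. Hence $u_E$ is invertible and $u_EJ=J'u_E$.

Suppose that $\Delta_{Y',w}$ is a summand of $U_0\Delta_{Y,v}$. Since $U_0'U_0\simeq T_0^n$, all elementary summands of $U_0'\Delta_{Y',w}$ belong to the cell $Y$. Taking syzygies, we get the same for every elementary module of $Y'$. Exchanging the roles of $U$ and $U'$ gives the bijection.

(2) Let $K$ be the split Grothendieck group of $\cD$, tensored with $\R$. For an exact sequence $0\to F_1\to P\to F\to0$ in $\cD$ with $P$ projective, put $\delta[F]=[P]-[F_1]$. By Schanuel's lemma, $\delta$ is a well-defined endomorphism of $K$, and it commutes with $U_0$. Now $\delta-1$ vanishes on projective modules, and
\[(\delta-1)[\Delta_{Y,v}]=[P_v]-\sum\nolimits_{w\in\partial Y}[\Delta_{Y,w}].\]
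So $\delta-1$ induces $\alpha$ on $\bE_0$, which gives the first identity. The second holds since projective modules have constant dimension vectors.

By Lemma~\ref{syz}(2), we have $[T_0F]+\delta[F]=Q(\underline{\dim}\,F)$ for $F\in\cD$. These dimension vectors span $\bG$ by Lemma~\ref{D}. This gives the third identity.

(3) Let $\theta$ be the first left derived functor of $j_!$. Since $U$ and $U_0$ are exact and preserve projective modules, we have $U\theta\simeq\theta U_0$. By \eqref{elem}, $\theta\Delta_{Y,v}$ is the kernel of $\bigoplus_{w\ne v}j_!\Delta_{Y,w}\to j_!P_v$. The module $j_!\Delta_{Y,w}$ has basis the $g_{cw}$, where the inner vertex $c$ lies in $Y$ or reaches $Y$ through $w$. Composition with $g_{wv}$ kills exactly those with $c\in Y$. So $\theta\Delta_{Y,v}=0$ for virtual $Y$, while for real $Y$
\[\theta\Delta_{Y,v}\simeq\bigoplus\nolimits_{w\in\partial Y\setminus\{v\}}\overline\cP(-,L_{w^+}).\]
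The latter module has support $Y$. We infer that $Y$ is real exactly when $Y'$ is, and that $U$ sends modules supported on $Y$ to modules supported on $Y'$. By Lemma~\ref{syz}(1), the functors $\overline U$ and $\overline{U'}$ restrict to a comparison. Moreover, $\theta$ induces the map $\sigma_Y(J-1)$, which equals $-\sigma_Y$ on $\R_0^{\partial Y}$. This gives the first identity.

For a direct sum $M$ of objects $L_i$ with $i\in Y$, there is a natural isomorphism
\[j^*\cP(-,M)\simeq\bigoplus\nolimits_{v\in\partial Y}\Delta_{Y,v}\otimes\overline\cP(L_{v^+},M),\]
which sends $g_{uv}\otimes g_{v^+i}$ on the right to $g_{ui}$. Hence $M\mapsto j^*\cP(-,M)$ induces a functor $\cP(\T_Y)\to\underline\cD$, and this functor intertwines $\overline U$ and $U_0$. As $\underline\cD$ is semisimple, so does its right exact extension
\[F\longmapsto\bigoplus\nolimits_v\Delta_{Y,v}\otimes F(L_{v^+}).\]
This extension induces $\sigma_Y^*$, which gives the second identity.
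\end{proof}

\section{The resolution graphs}
In this section, we recover a tree from the linear maps in Proposition~\ref{inter}.

Subdivide each edge of $\T$ whose ends have equal depth, and call the new vertices \emph{virtual}. The old depths do not change, and now the depth changes by one along every edge. A \emph{cluster} is a connected component of $\{a\mid h(a)\ge l\}$ in the subdivided tree, for some $l\geq1$. The clusters form a rooted tree under inclusion, so we speak of parents, children and siblings. The children of the largest cluster correspond to the cells. A cluster without children is a single vertex.

Let $\partial Y$ be the set of vertices outside a cluster $Y$ and adjacent to it. Label each edge from $Y$ to $\partial Y$ by a variable $z_Y$. Every edge receives exactly one label. We write $z_0$ for the label of the edges at the leaves. For $v\in\partial Y$, let $B(Y,v)$ be the component of the complement of $Y$ which contains $v$. Consider the quadratic form
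\[q(x)=\sum_Yz_Y\sum_{v\in\partial Y}x\big(\partial\T\cap B(Y,v)\big)^2,\qquad x\in\R_0^{\partial\T}.\]
Denote by $\Psi_\T(z)$ its determinant with respect to the standard inner product.

\begin{lem}\label{psi}
A comparison between $\T$ and $\T'$ gives a bijection of clusters which preserves inclusions, virtual vertices and the numbers $|\partial Y|$, and for which $\Psi_\T=\Psi_{\T'}$.
\end{lem}

\begin{proof}
The bijection is obtained by iterating Proposition~\ref{inter}. Define $\kappa\colon\bP_0\to\overline\bG$ recursively by
\[\kappa=\beta\circ\bigoplus\nolimits_Y\big(z_Y+\sigma_Y^*\kappa_Y\sigma_Y\big)\circ\alpha^{-1}.\]
Here, $Y$ runs over the cells, $\kappa_Y$ is the map attached to $\T_Y$, and the second summand is omitted for virtual $Y$. The formula makes sense, since $\beta\sigma_Y^*$ kills constant vectors. Proposition~\ref{inter} and induction give $u_G\kappa=\kappa'u_P$.

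Let $\sigma\colon\R_0^{\partial\T}\to\bP_0$ be induced by $p\mapsto p^+$, with transpose $\sigma^*\colon\overline\bG\to\R_0^{\partial\T}$. By \eqref{flow}, $\beta$ is the transpose of $\alpha^{-1}$. It follows from \eqref{flow} and induction that $q$ is the form of the operator $z_0+\sigma^*\kappa\sigma$. Therefore
\[\Psi_\T=z_0^{e-|V|}\det(z_0+\sigma\sigma^*\kappa).\]
The map $\sigma\sigma^*$ is $Q$ followed by the projection onto $\bP_0$ along $m=Q(1,\dots,1)$. Hence it is intertwined by $u_G$ and $u_P$. So the operators $\sigma\sigma^*\kappa$ for the two trees are conjugate.
\end{proof}

From now on, we fix two trees with a bijection as in Lemma~\ref{psi}. We view them as electrical networks, with grounded leaves and positive resistances $z_Y$; see \cite{DS}. Thus $q(x)$ is the energy of the flow with boundary values $x$.

A \emph{branch} is either the whole tree with a chosen root, or a component left by deleting an edge, rooted at the end of that edge. Denote by $\rho(B)$ the effective resistance from the root $a$ of a branch $B$ to the ground. It is zero if $a$ is a leaf. Otherwise it is the rational function given by
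\begin{equation}\label{ohm}
\frac1{\rho(B)}=\sum_c\frac1{z_{ac}+\rho(B_c)}.
\end{equation}
Here, $c$ runs over the neighbours of $a$ in $B$, $z_{ac}$ is the label of the edge, and $B_c$ is the branch beyond it.

\begin{lem}\label{branch}
Let $B$ and $B'$ be branches of the two trees, with inner roots. Assume that the smallest clusters containing the roots correspond, and that $\rho(B)=\rho(B')$. Then $B$ and $B'$ are isomorphic as labelled rooted trees.
\end{lem}

\begin{proof}
Let $W$ be the smallest cluster containing the root $a$ of $B$. An edge at $a$ has label $z_W$, or $z_S$ for a child $S$ of $W$. Each $z_S$ occurs at most once at $a$.

Let the variables of all children of $W$ other than $S$ tend to infinity, which deletes their edges. The limit of $1/\rho(B)$ depends on $z_S$ if and only if $z_S$ labels an edge of $B$ at $a$. In this case, the corresponding term of \eqref{ohm} is the only one involving $z_S$, and it tends to zero as $z_S\to\infty$. So $\rho(B)$ determines this term.

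The remaining terms have the form $1/(z_W+\rho(B_c))$, with $\rho(B_c)$ independent of $z_W$. They are determined by partial fractions in $z_W$. Thus $\rho(B)$ determines the multiset of pairs $(z_{ac},\rho(B_c))$. Each label tells us whether $c$ is a leaf and, if not, which is the smallest cluster containing $c$. We conclude by induction on the size of $B$.
\end{proof}

For a cluster $Y$ and $v\in\partial Y$, put $\rho_v=\rho(B(Y,v))$. It does not involve $z_Y$. Set
\[p_Y(t)=\prod\nolimits_{v\in\partial Y}(t+\rho_v),\]
and denote its derivative in $t$ by $\dot p_Y$.

\begin{lem}\label{poly}
We have $p_Y=p_{Y'}$ for each cluster $Y$.
\end{lem}

\begin{proof}
Put $z_S=0$ for all $S\subsetneq Y$, and consider the surjection $\R_0^{\partial\T}\to\R_0^{\partial Y}$ which sums over each $B(Y,v)$. On its kernel, $q$ is positive definite and independent of $z_Y$. The minimum of $q$ on the fibre over $y$ is $\sum_v(z_Y+\rho_v)y_v^2$. The determinant of the latter form on $\R_0^{\partial Y}$ is $\dot p_Y(z_Y)/|\partial Y|$. So $\Psi_\T$ specializes to $\dot p_Y(z_Y)$ times a nonzero factor independent of $z_Y$. Comparing leading coefficients, we get $\dot p_Y=\dot p_{Y'}$.

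It remains to find one value of $t$ at which $p_Y$ and $p_{Y'}$ agree. We use induction, starting from the largest cluster, for which $p_Y=t^e$. Let $W$ be the parent of $Y$.

Suppose that $Y$ has no sibling. Then $W=Y\cup\partial Y$, and \eqref{ohm} gives
\[\dot p_Y(0)/p_Y(0)=\dot p_W(z_W)/p_W(z_W).\]
Hence $p_Y(0)=p_{Y'}(0)$.

Suppose that $Y$ has a sibling $S$, lying in $B(Y,v)$. The sum $\Sigma=\sum_{w\in\partial Y}\rho_w$ can be read off from $\dot p_Y$, so it is the same for both trees. Only its term $\rho_v$ involves $z_S$.

Let $a\in\partial S$ be the vertex nearest to $v$. Remove from $B(Y,v)$ the edge from $a$ to $S$ and everything beyond it. What remains is still grounded, since $v$ and $a$ have paths of decreasing depth to the leaves. In this network, let $G_S(c)>0$ be the potential at an inner vertex $c$ when a unit current enters at $v$. As $z_S\to\infty$, the removed part has conductance $\lambda/z_S+O(z_S^{-2})$, where $\lambda=1-1/|\partial S|$. Restoring it is a rank one change of the grounded Laplacian. Hence
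\begin{equation}\label{asy}
\rho_v=G_S(v)-\lambda\,G_S(a)^2z_S^{-1}+O(z_S^{-2}).
\end{equation}
Thus $\Sigma$ determines $G_S(a)$.

We claim that $G_S(a)$ decides whether $a=v$. If $a=v$, it is an effective resistance, so it is nondecreasing in every variable. If $a\neq v$, then $[v,a]$ passes through another sibling $S_1$. The descending paths from $v$ and $a$ do not involve $z_{S_1}$. So, as $z_{S_1}\to\infty$, the potential at $v$ stays bounded, the current through $S_1$ tends to zero, and $G_S(a)$ tends to zero. This proves the claim.

The first sibling on a path from $Y$ to any sibling satisfies $a=v$. Choose such an $S$. By the claim, also $a'=v'$ in the second tree. The difference $\rho_v-\rho_{v'}$ is independent of $z_S$, since the two sums $\Sigma$ agree. By \eqref{asy}, it tends to $G_S(a)-G_{S'}(a')=0$. Therefore $p_Y$ and $p_{Y'}$ have the common root $-\rho_v$.
\end{proof}

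\begin{proof}[Proof of Proposition~\ref{propB}]
Lemmas~\ref{comp} and \ref{psi} give a bijection of clusters. Choose a cluster $Y$ without children, and root the subdivided trees at the vertices $Y$ and $Y'$. The first has resistance $p_Y(z_Y)/\dot p_Y(z_Y)$, and by Lemma~\ref{poly} so has the second. By Lemma~\ref{branch}, they are isomorphic as labelled trees. A virtual vertex is the common end of the two edges carrying its label, so the isomorphism matches the virtual vertices. Hence $\T\simeq\T'$.
\end{proof}

\section{The fundamental cycle}
In this section, we show that a nonreduced fundamental cycle produces too many syzygies to be compatible with Lemma~\ref{D}.

Let $R$ be any rational surface singularity. Fix a curve $E_i$ with $Z\cdot E_i<0$, and let $r$ be its coefficient in $Z$. Let $C$ be a curvette meeting $E_i$. Choose $f$ as in \eqref{div}, with $C$ among the $C_p$. Choose a second such element $g$, whose curvettes are disjoint from the $C_p$. Then $f,g$ is a regular sequence, and $\cO_C=\C[[s]]$ with $s^r=g$. We view $\cO_C$ as an $R$-module. Note that $\m\cO_C=g\cO_C$.

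\begin{lem}\label{curv}
Let $\cX$ be a nonzero full subcategory of $\Dsg(R)$ which is closed under shifts, finite direct sums and summands. If $\m$ annihilates its objects, then $\cX$ contains $\cO_C$ and $R/\m$.
\end{lem}

\begin{proof}
The restriction of $\cO_X(-Z)$ to $\bigcup C_p$ has kernel $f\cO_X$. Since $H^1(\cO_X)=0$, we get $\m/(f)=g\prod_p\cO_{C_p}$. In particular, $\m^2\subseteq(f,g)$.

Choose a nonzero $N\in\cX$ which is the kernel of a minimal free cover $F\to M$ of a reflexive module. Then $N/(f,g)N$ embeds in $\m F/(f,g)F$, so it is annihilated by $\m$. Hence $N/fN$ is a torsion-free module over $g^{-1}(\m/(f))=\prod_p\cO_{C_p}$, of positive rank on each factor. So $\cO_C$ is a summand of $N/fN$. In $\Dsg(R)$ we have $N/fN\simeq N\oplus N[1]$, whence $\cO_C\in\cX$. In the same way, $\cO_C/g\cO_C\simeq(R/\m)^r$ lies in $\cX$.
\end{proof}

The proof also shows that the minimal syzygy of a reflexive module has no free summand.

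For a curvette $C'$, put $\Lambda=\cO_{C'\cap Z}$, and set $\gamma_{C'}(N)=\widetilde N\otimes\Lambda$ for reflexive $N$. If $N$ has no free summand, then a map $N\to N'$ factoring through a free module has image in $\m N'$. Such a map is killed by $\gamma_{C'}$.

Let $F_\bullet$ be the minimal free resolution of $\cO_C$, with $F_0=R[s]/(s^r-g)$. Lift multiplication by $s$ from $F_0$ to $F_\bullet$.

\begin{lem}\label{free}
For $n\geq1$, $\gamma_{C'}(\Omega^n\cO_C)$ is a module over $\Lambda[s]/(s^r)$, of rank $r(-Z^2-1)^{n-1}$ over $\Lambda$. It is free over $\Lambda[s]/(s^r)$ if $C'\cap C=\emptyset$. It is not free if $C'=C$ and $r\geq2$.
\end{lem}

\begin{proof}
Put $M_n=\Omega^n\cO_C$, which is reflexive for $n\geq 1$. Consider the vector bundles
\[\cK_1=\Ker(\pi^*F_0\to\cO_C),\qquad\cK_{n+1}=\Ker(\pi^*F_n\to\widetilde M_n).\]
We claim that $\widetilde M_n=\cK_n(-Z)$ inside $\pi^*F_{n-1}$. Minimality gives $\widetilde M_n\subseteq\cK_n(-Z)$, since a local equation of $Z$ is regular on $\pi^*F_{n-1}/\cK_n$. Equality is clear outside $E$. The sheaf $\cK_n/\widetilde M_n$ embeds in the homology of $\pi^*F_\bullet$, so it is killed by the annihilator of $\cO_C$. This annihilator generates $\cO_X(-Z-C)$ by Lemma~\ref{rat}(2). So equality holds outside $C$ as well. Both sheaves are locally free and they agree outside a point, which proves the claim.

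By construction, $H^0(\cK_n)=M_n=H^0(\widetilde M_n)$ and $H^1(\cK_n)=0=H^1(\widetilde M_n)$. So $\cK_n|_Z$ has no cohomology. Restricting the sequence defining $\cK_{n+1}$ to $Z$, we get $F_n/\m F_n\simeq H^0(\widetilde M_n|_Z)$. Multiplication by $g$ embeds $\cK_n|_Z$ in $\widetilde M_n|_Z$. Passing to its cokernel, we obtain
\begin{equation}\label{fibre}
F_n/\m F_n\simeq\bigoplus\nolimits_{C''}\gamma_{C''}(M_n),
\end{equation}
where $C''$ runs over the curvettes of $g$. The claim also gives exact sequences
\begin{equation}\label{rec}
0\to\gamma_{C'}(M_{n+1})\to(F_n/\m F_n)\otimes\Lambda\to\gamma_{C'}(M_n)\to0.
\end{equation}
These maps commute with $s$, and $s^r=g$ acts as zero on $F_n/\m F_n=\operatorname{Tor}^R_n(\cO_C,R/\m)$. Since $M_1$ has rank $r$ and $\sum C''\cdot Z=-Z^2$, the first assertion follows.

The sheaf $\cK_1$ is an ideal of $\cO_X[s]/(s^r-g)$, and it is the unit ideal outside $C$. At $C\cap E$, choose formal coordinates $y,z$ with $g=y^r$, $C=\{z=0\}$ and $y|_C=s$. There $\cK_1$ is the ideal $(z,s-y)$ of $\C[[y,z,s]]/(s^r-y^r)$, which is not principal for $r\ge2$. This proves the other assertions for $n=1$.

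Assume that they hold for $n$. By \eqref{fibre}, the middle term of \eqref{rec} is free over the local selfinjective algebra $\Lambda[s]/(s^r)$. So one end term is free if and only if the other is.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propC}]
Let $R$ be singularly equivalent to $H=H(\T)$. The group $K_0(\Dsg(H))$ is generated by the $L_i$ with $i$ inner. The sequences $\eta_i$ give relations whose matrix is the grounded Laplacian of $\T$, which is nonsingular. So this group is finite. The divisor class group of $R$ is a quotient of $K_0(\Dsg(R))$. Hence it is finite, and $R$ is rational by \cite[Theorem~17.4]{Lip}.

Identify the two singularity categories, and let $\cX$ consist of the objects isomorphic to shifts of objects in $\iota\cA$. By \eqref{centre}, these are the objects annihilated by $\mathfrak n$. The singularity of $R$ is isolated, so a power of $\m$ annihilates all the $\iota L_i$, and hence all objects. Thus $\m$ acts through $\mathfrak n$, and Lemma~\ref{curv} applies to $\cX$.

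Let $\psi$ be a morphism in $\cX$. Up to isomorphism, $\psi=\iota(\psi_0)[n]$ with $\psi_0$ in $\cA$. Since $T_0$ is exact, a projective presentation of $\Ker\cA(-,\psi_0)$ gives one of the functor $\Ker\cX(-,\psi)$. The former kernel lies in $\cD$, which has countably many isomorphism classes. So there are only countably many functors $\Ker\cX(-,\psi)$ up to isomorphism.

Take $E_i$ and $r$ as above. For each curvette $C$ meeting $E_i$, the triangle
\[\cO_C\xrightarrow{\ s\ }\cO_C\longrightarrow R/\m\longrightarrow\cO_C[1]\]
lies in $\cX$. Hence $\Coker\cX(-,s)$ is one of these functors. As $E_i$ is uncountable, there are disjoint curvettes $C$ and $C'$ meeting $E_i$ whose functors are isomorphic.

Such an isomorphism amounts to finitely many morphisms between $\cO_C$ and $\cO_{C'}$, and endomorphisms of them, subject to finitely many identities. By Lemma~\ref{KV}, these data exist in the stable module category after applying $\Omega^n$ for large $n$. Now apply $\gamma_{C'}$. The cokernels of $s$ on $\gamma_{C'}(\Omega^n\cO_C)$ and on $\gamma_{C'}(\Omega^n\cO_{C'})$ are then isomorphic over $\Lambda$. So these two $\Lambda[s]/(s^r)$-modules have the same minimal number of generators. By Lemma~\ref{free}, they have the same dimension and the first is free. Hence the second is free, and $r=1$.

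We have shown that the effective cycle $D=Z-E$ satisfies $Z\cdot D=0$. Thus $E\cdot D=-D^2$. Since $\chi(\cO_Z)=\chi(\cO_E)=1$, the Riemann--Roch formula gives $-(D^2+K_X\cdot D)/2=E\cdot D$. Therefore $D^2=K_X\cdot D\geq0$, and $D=0$ by negative definiteness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the graphs are isomorphic. Then $R'$ is minimal by \cite{Art}, and both rings are singularly equivalent to $H(\T(R))$ by Proposition~\ref{propA}. Conversely, suppose that $R$ and $R'$ are singularly equivalent. Then $R'$ is minimal by Propositions~\ref{propA} and \ref{propC}. Hence $\T(R)\simeq\T(R')$ by Propositions~\ref{propA} and \ref{propB}.
\end{proof}

We end with two singularities which the usual numerical invariants do not separate.

\begin{exm}
Consider the star-shaped graphs with a central $(-3)$-curve meeting three curves of self-intersections $-2,-15,-19$ and $-3,-7,-26$, respectively. Both define minimal singularities of multiplicity $33$ with four exceptional curves. Both singularity categories have Grothendieck group $\mathbb Z/1357$. The central vertex is a cluster $Y$, and the two polynomials $p_Y$ are
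\[(t+z_0)\Big(t+\frac{z_0}{14}\Big)\Big(t+\frac{z_0}{18}\Big)\quad\text{and}\quad\Big(t+\frac{z_0}2\Big)\Big(t+\frac{z_0}6\Big)\Big(t+\frac{z_0}{25}\Big).\]
So the two singularities are not singularly equivalent.
\end{exm}

\end{document}
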